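\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}

\title[Wahl degenerations and exceptional bundles]{Wahl degenerations and exceptional bundles on rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
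\begin{document}
\maketitle

\section{Introduction}

In 2011 P.~Hacking attached an exceptional vector bundle to a smoothing of a Wahl singularity on a surface with $p_g=q=0$ \cite{H13}. Such a degeneration has no vanishing cycles, and the hope was that the bundles on a smooth surface would determine the boundary of its moduli space. For the projective plane he proved that they do, by comparing two known classifications. We prove this for every polarized rational surface $(Y,H)$ with $K_Y\cdot H<0$. There is no bound on the Picard number, and $-K_Y$ need not be effective.

A \emph{Wahl singularity} of index $n$ is a cyclic quotient singularity of type $\frac1{n^2}(1,na-1)$, where $0<a<n$ are coprime. If $Y_X$ is the general fiber of a $\bQ$-Gorenstein smoothing of a surface $X$ with Wahl singularities, specialization identifies $H_2(Y_X,\bQ)$ with $H_2(X,\bQ)$. A vector bundle $F$ is \emph{exceptional} if $\Ext^*(F,F)=\bC$.

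Fix a smooth projective rational surface $Y$ and an ample divisor $H$ with $K_Y\cdot H<0$, and put $\Lambda=\Pic Y$. A \emph{Wahl degeneration of $(Y,H)$} is a pair $(X,\varphi)$ of the following kind. The surface $X$ is normal and projective, has exactly one singular point, which is a Wahl singularity, and admits a $\bQ$-Gorenstein smoothing. The \emph{marking} $\varphi\colon H_2(Y_X,\bZ)\to\Lambda$ is an isometry preserving the canonical class, such that $\varphi^{-1}H$ is ample on $X$. It follows that $Y_X$ is a deformation of the polarized surface $Y$ (\S\ref{wahl} and Proposition~\ref{irred}). Two Wahl degenerations are in the same \emph{deformation class} if they are joined by equisingular families of Wahl degenerations with locally constant marking.

\begin{thm}\label{main}
Let $Y$ be a smooth projective rational surface and $H$ an ample divisor with $K_Y\cdot H<0$.
\begin{enumerate}
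\item For each Wahl degeneration $(X,\varphi)$ of $(Y,H)$ there is a unique $H$-stable exceptional bundle $F$ on $Y$ with the rank and first Chern class of Hacking's bundle. The assignment $(X,\varphi)\mapsto F$ induces a bijection
$$
\left\{\begin{array}{c}\text{deformation classes of}\\ \text{Wahl degenerations}\\ \text{of }(Y,H)\end{array}\right\}
\longrightarrow
\left\{\begin{array}{c}H\text{-stable exceptional bundles}\\ \text{of rank }>1\text{ on }Y,\\ \text{up to duals and twists}\end{array}\right\}.
$$
\item Each deformation class is irreducible, and its members satisfy $H^2(T_X)=0$.
\item The class corresponding to $F$ contains a surface $X$ with an irreducible anticanonical curve having a node at the singular point, and with the following property. If $H'$ is an ample divisor on $Y$ with $K_Y\cdot H'<0$, then $F$ is $H'$-stable if and only if $H'$ is ample on $X$.
\end{enumerate}
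\end{thm}

\begin{rem}
Enlarge the moduli stack of marked deformations of $(Y,H)$ by allowing one Wahl singularity. By (2) the enlarged stack is smooth and its boundary is a divisor. By (1) and (2) the irreducible components of this divisor are indexed by the stable exceptional bundles on any one smooth member.
\end{rem}

\begin{rem}
The case $Y=\bP^2$ is \cite[\S6]{H13}. For a del Pezzo surface, Hacking announced that every exceptional bundle comes from a degeneration; see \cite{P18} and \cite[\S8]{UZ25}. Urz\'ua and Z\'u\~niga \cite{UZ25} determined the Wahl singularities occurring in each degree $K^2>0$ and gave models for the degenerate surfaces. Toric degenerations of such surfaces are studied in \cite{UZ25}, \cite{Z26}, \cite{MZ26}. To our knowledge, the fact that the bundle determines the deformation class was known only for $\bP^2$. The del Pezzo case of the theorem is spelled out in \S\ref{delpezzo}.
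\end{rem}

\begin{rem}
The hypothesis cannot be weakened to $p_g=q=0$ and $K_Y\cdot H\le0$. An Enriques surface has stable exceptional bundles of odd rank $n>1$ \cite{Y03}. It has no Wahl degeneration of odd index, because the associated bundle would satisfy $c_1\cdot K_Y\equiv\pm a \bmod n$. We prove nothing about surfaces of general type.
\end{rem}

Both directions of the proof move the polarization along the line $H+sK$. On the minimal resolution of $X$ this produces a sequence of contractions which depends only on the Picard lattice, and irreducibility follows (\S\ref{cycles}). On $Y$ it breaks $F$ into exceptional bundles of smaller rank, and pushes these down through $(-1)$-curves until we reach $\bP^2$ or a Hirzebruch surface (\S\ref{variation}). We then reverse each step on the geometric side by a toric modification of an anticanonical pair (\S\ref{blowup}).

Several ingredients have precedents. Differences of slopes play the role of boundary curves in \cite{HP11} and \cite{P18}. Our toric modifications are the special fibers of the flips and divisorial contractions of \cite{HTU17}, and the relation between antiflips and mutations is due to \cite{TU22}. The use of rigid sheaves and of descent through a $(-1)$-curve comes from \cite{KO95}. The destabilization of exceptional bundles on Hirzebruch surfaces is described in \cite{CH21}. Proposition~\ref{irred} extends the classification of deformation types of anticanonical pairs (\cite{GHK15}, and \cite{LM16} in the symplectic setting) to cycles in which some components exist only as homology classes.

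\bigskip
\noindent\emph{Notation}. The ground field is $\bC$. Stability always means slope stability, and a twist is a tensor product with a line bundle. We write $K$ for the canonical class and often suppress markings and pullbacks. For a class $x\in K_0(Y)$ of nonzero rank we put $\nu(x)=c_1(x)/\rk x\in\Lambda_\bQ$ and $\mu_L(x)=L\cdot\nu(x)$. Standard facts on the Euler form, stability, and the cone theorem are collected in \S\ref{background}.

\section{Wahl singularities}\label{wahl}

Let $P\in X$ be a Wahl singularity $\bC^2_{u,v}/\frac1{n^2}(1,na-1)$. Its local class group is $\bZ/n^2\bZ$, generated by $(v=0)$, and $K_X$ generates the subgroup of index $n$. Taking the local class modulo $K_X$ gives a homomorphism
$$j\colon \Cl X\to\bZ/n\bZ,\qquad j(v=0)=1 .$$
Exchanging $u$ and $v$ replaces $(j,a)$ by $(-j,n-a)$. We use the following form of Hacking's theorem.

\begin{thm}[{\cite[Theorem~1.1 and its proof]{H13}}]\label{hacking}
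Let $X$ be a normal projective surface whose only singularity is $P$. Suppose $X$ has a $\bQ$-Gorenstein smoothing with rational general fiber $Y_X$. Then $H^1(\cO_X)=H^2(\cO_X)=0$, the group $\Cl X=H_2(X,\bZ)$ maps onto the local class group, and $H_2(Y_X,\bZ)=\ker j$. There is an exceptional bundle of rank $n$ on $Y_X$ with $c_1=nA$, where $j(A)=1$ and $nA\cdot K\equiv-a\bmod n$. If a divisor class is ample on $X$, the bundle on the general fiber is stable with respect to it.
\end{thm}

This applies to a Wahl degeneration of $(Y,H)$. Indeed $Y_X$ is birationally ruled since $K\cdot H<0$, and then the formula $K^2+b_2=10-8q$ gives $q=0$. The minimal resolution $\tilde X$ has $q=0$ and $K\cdot H<0$, so it is rational too.

Let $X$ be a rational surface as in Theorem~\ref{hacking}, with an isometry $\varphi\colon\ker j\to\Lambda$ preserving $K$. We call
$$\nu(X,\varphi)=\varphi(A)\in\Lambda_\bQ/\Lambda$$
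the \emph{slope} of $(X,\varphi)$. It is defined up to sign and is constant in equisingular families.

\begin{lem}\label{lattice}
Suppose $\nu(X,\varphi)=\pm\nu(X',\varphi')$. Then there is an isometry $\Pic\tilde X\to\Pic\tilde X'$ which preserves $K$, carries the chain of exceptional curves to the chain of exceptional curves, and induces $\varphi'^{-1}\varphi$ on their orthogonal complements.
\end{lem}

\begin{proof}
Order the coordinates so that the slopes are equal, say to $\nu$. The integer $n$ is the order of $\nu$, and $a\equiv-n\nu\cdot K \bmod n$. So the singularities have the same type. Let $R$ be the lattice spanned by the exceptional chain. Since $\Cl X\to R^*/R=\bZ/n^2\bZ$ is onto, $R$ is primitive in the unimodular lattice $\Pic\tilde X$. Hence $\Cl X=\Lambda+\bZ\nu$, its dual lattice is $\Pic X$, and
$$\Pic\tilde X=\Cl X\times_{R^*/R}R^*.$$
The same holds for $X'$. It remains to show that divisors $A$ on $X$ and $A'$ on $X'$ with local class $(v=0)$ agree in $\Cl X/\Pic X$.

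Put $q(B)=B^2+K\cdot B\in\bQ/2\bZ$. By adjunction on the resolution, $q(B)$ depends only on $(n,a)$ and the local class of $B$. So $q(A)=q(A')$. As $A\equiv A'\bmod\Lambda$, we have $A'\equiv(1+kn)A \bmod \Pic X$ for some $0\le k<n$. The number $w=n^2A^2$ is an integer congruent to $-1$ modulo $n$, and
$$q(A')-q(A)=2kw/n+k^2w+k\,(nA\cdot K).$$
This is an integer only if $k=0$ or $k=n/2$. In the second case $w$ and $nA\cdot K$ are odd, so the integer is odd. Therefore $k=0$.
\end{proof}

\section{Cycles of rational curves}\label{cycles}

Let $M$ be the Picard lattice of a smooth rational surface and $K\in M$ its canonical class. A \emph{numerical cycle} is a sequence $d_1,\dots,d_m\in M$, $m\ge1$, with sum $-K$, such that for $i\ne j$ the product $d_i\cdot d_j$ is the number of edges joining the vertices $i$ and $j$ of an $m$-gon. If $m\ge2$ it follows that $d_i^2+K\cdot d_i=-2$.

Fix a numerical cycle, a subset $I\subset\{1,\dots,m\}$, and a class $A\in M_\bR$ with $A\cdot d_i>0$ for all $i$. Let $\cS=\cS(A)$ be the moduli stack of the following data:
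\begin{enumerate}
\item a smooth projective rational surface $S$ with an isometry $\Pic S\simeq M$ preserving $K$, such that $A$ is ample;
\item distinct irreducible rational curves $D_i\in|d_i|$, $i\in I$, whose union $D_I$ is nodal.
\end{enumerate}
The classes $d_i$ with $i\notin I$ need not be effective. We call $I$ \emph{full} if $I=\{1,\dots,m\}$. If $I$ is full we add to the data an ordering of the two nodes of $D_I$ when $m=2$, and of the two branches at the node when $m=1$.

\begin{prop}\label{irred}
If $\cS$ is nonempty then it is irreducible, and each of its members satisfies $H^2(T_S(-\log D_I))=0$.
\end{prop}

\begin{proof}
Ampleness is an open condition, and any two members of $\cS(A)$ lie in $\cS(A')$ for $A'$ near $A$. So we may assume that $A$ is generic in the sense of \S\ref{scaling}. We use induction on the rank of $M$. Recall that if $x\in M$ has $\chi(x)\ge1$, then $x$ or $K-x$ is effective.

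\emph{Step 1: the first wall does not depend on $S$.} For a member $S$, let $s$ be the nef threshold of $A+sK$ and $e$ the class of the extremal curve. We have $\chi(e)\ge1$ and $A\cdot(K-e)<0$, so $e$ is effective on every member. Thus the threshold of every member is at most $s$. By symmetry $s$ does not depend on $S$, and by genericity neither does $e$. Put $L=A+sK$.

We claim that $L\cdot d_i\ge0$. Otherwise $(A+tK)\cdot d_i=0$ for some $0<t<s$. Then $K\cdot d_i<0$, so $\chi(d_i)\ge1$. As $A\cdot(K-d_i)<0$, the class $d_i$ is effective, which contradicts the ampleness of $A+tK$.

\emph{Step 2: contraction.} Suppose $e$ is the class of a $(-1)$-curve $E$. If $L\cdot d_i=0$, then $d_i$ is a positive multiple of $e$, so $d_i=e$ by adjunction. If $L\cdot d_i>0$, then $e\cdot d_i\ge0$. Indeed, otherwise $m\ge2$ and $\chi(e-d_i)=-e\cdot d_i\ge1$. But $e-d_i$ has negative degree on $L$, and $K-e+d_i=-e-\sum_{j\ne i}d_j$ has negative degree on $A$.

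So either $e$ is one of the $d_i$, or $e$ has product $1$ with one $d_i$ and $0$ with the others. In both cases the nonzero projections of the $d_i$ to $e^\perp$ form a numerical cycle, on which the generic class $L$ is positive.

The curve $D=E\cup D_I$ is nodal, except perhaps when $m\le3$, $e=d_i$, and $I$ is the complement of $i$. In that case $D$ is anticanonical and may have a triple point or a tacnode. The sheaf $T_S(-\log D)$ contains $T_S(-D)=\Omega_S$ with quotient supported on $D$, so its $H^2$ vanishes. Hence there is no obstruction to deforming $S$ and the components of $D$ so that this point breaks into nodes. So the members for which $D$ is nodal are dense in $\cS$, and for irreducibility we may assume that $i\in I$ if $e=d_i$.

Contracting $E$ now defines a morphism $\cS\to\cS'$ to a stack of the same kind for the lattice $e^\perp$ and the class $L$. The center of the blowup is a prescribed node, or an arbitrary point of a prescribed curve, or an arbitrary point of the surface, subject only to open conditions. So $\cS$ is open in a stack which is smooth over $\cS'$ with irreducible fibers, and it is irreducible by induction.

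The group $H^2(T_S(-\log D_I))$ is dual to $H^0(\Omega_S(\log D_I)\otimes K)$. When $D$ is nodal, a section of this sheaf pushes forward to a section of the corresponding sheaf on the contracted surface, so it is zero. When $D$ is not nodal, the group is a quotient of $H^2(T_S(-\log D))=0$.

\emph{Step 3: the last surface.} Suppose $S=\bP^2$, or $e$ is the fiber of a ruling of a Hirzebruch surface. By Step~1 we have $D_I\cdot e\le-K\cdot e$. On $\bP^2$ it follows that $\Omega(\log D_I)\otimes K$ embeds in $\Omega$. In the ruled case its restriction to a general fiber is an extension of line bundles of negative degree. In both cases it has no sections.

If some $D_i$ has negative square, this determines $S$. Otherwise the $D_i$ deform along with $S$, so the members with $S=\bP^2$, $\bF_0$ or $\bF_1$ (according to $M$) are dense. The marking is determined by $K$ and $e$, so we may fix the marked surface $S$. Unless $I$ is full and $m\le2$, the configurations $D_I$ form an open subset of a product of linear systems.

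Let $I$ be full and $m=2$, with $D_1^2\le D_2^2$. The curves are a line and a conic, two sections, or a fiber and a bisection on $\bF_0$ or $\bF_1$. In each case $H^1(\cO_S(D_2-D_1))=0$. So $|D_2|$ cuts out an arbitrary pair of points on $D_1$, and the configurations with ordered nodes form an irreducible family. Finally let $I$ be full and $m=1$. The node lies in the open orbit of the automorphism group of $S$, and there the sections of $-K$ have arbitrary $2$-jets. So the ordered pair of tangent lines is arbitrary, and again the family is irreducible.
\end{proof}

\begin{cor}\label{injective}
The Wahl degenerations of $(Y,H)$ with a given slope $\pm\nu$, if there are any, form an irreducible family. They satisfy $H^2(T_X)=0$.
\end{cor}

\begin{proof}
By Lemma~\ref{lattice} their minimal resolutions are marked by a single lattice $M$, with exceptional curves in fixed classes $d_1,\dots,d_r$. Put $d_{r+1}=-K-\sum_{i\le r}d_i$ and $I=\{1,\dots,r\}$. This is a numerical cycle, and $H\cdot d_{r+1}=-K\cdot H>0$. Choose an exceptional divisor $Z$ with $Z\cdot d_i<0$ for $i\le r$.

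Consider the marked pairs $(S,D_I)$ such that $H$ is ample on the contraction $X$ of $D_I$. This is an open condition, and any two such pairs lie in $\cS(H-\epsilon Z)$ for small $\epsilon>0$. By Proposition~\ref{irred} they form an irreducible stack and satisfy $H^2(T_S(-\log D_I))=0$. This vanishing implies that $H^2(T_X)=0$ and that $X$ has a $\bQ$-Gorenstein smoothing \cite[Theorem~2]{LP07}. The general fiber has $q=0$ and $K\cdot H<0$, so it is rational. By Theorem~\ref{hacking} every such $X$ is a Wahl degeneration of $(Y,H)$ with slope $\pm\nu$.
\end{proof}

\section{Blowup construction}\label{blowup}

An \emph{exceptional pair} in $K_0(Y)$ is a pair $(x,y)$ with $\chi(x,x)=\chi(y,y)=1$ and $\chi(y,x)=0$. An \emph{exceptional sequence} is a sequence $x_1,\dots,x_k$, $k\ge1$, of classes of positive rank with $\chi(x_i,x_i)=1$ and $\chi(x_j,x_i)=0$ for $i<j$. We extend it to all $i\in\bZ$ by $x_{i+k}=x_i(-K)$. By Serre duality any $k$ consecutive terms form an exceptional sequence. Write $n_i=\rk x_i$ and $\nu_i=\nu(x_i)$.

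For a primitive vector $u\in\bZ^2$ let $T_u(v)=v+(v\wedge u)u$. If $v$ is primitive and $n=v\wedge u>0$, the cone $\langle v,T_uv\rangle$ defines a Wahl singularity of index $n$, or a smooth point if $n=1$. Every Wahl singularity has this form.

A \emph{Wahl pair} $(X,D)$ consists of a normal projective rational surface $X$ and a cycle of rational curves $D=D_1+\dots+D_k\in|-K_X|$ with nodes $P_i\in D_{i-1}\cap D_i$. For $k=1$ the cycle is an irreducible nodal curve. We require that $X$ is smooth away from the nodes, and that near each node $(X,D)$ is the toric pair given by a cone as above. Near $P_i$ a Weil divisor $B$ is linearly equivalent to a combination $sD_{i-1}+s'D_i$ of the two branches. We put $j_i(B)=s-s'$, which is well defined modulo the index of $P_i$. Up to sign this is the homomorphism $j$ of \S\ref{wahl}.

A \emph{realization} of the exceptional sequence $x_1,\dots,x_k$ is a Wahl pair in which $P_i$ has index $n_i$, together with an isometry $\varphi\colon\Cl(X)_\bQ\to\Lambda_\bQ$ such that
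\begin{equation}\label{real}
\varphi(D_i)=\nu_{i+1}-\nu_i,\qquad \varphi(B)\equiv\sum_{i=1}^k j_i(B)\,\nu_i\bmod\Lambda
\end{equation}
for all $i$ and all Weil divisors $B$. In particular $\varphi(K_X)=K_Y$. These conditions are unchanged if we shift the indices or twist the sequence. For $L\in\Lambda_\bR$, we call the realization \emph{$L$-ample} if $L$ is ample on $X$. We call it \emph{$L$-good} if $L$ is nef on $X$ and positive on every curve disjoint from $D$.

\begin{lem}\label{ample}
Suppose a realization is $L$-good, $t>0$, and $L-tK$ is positive on each $D_i$. Then it is $(L-tK)$-ample.
\end{lem}

\begin{proof}
The class $L-tK=L+tD$ is positive on every curve, and its square is at least $t(L+tD)\cdot D>0$. Now apply the Nakai criterion for real classes.
\end{proof}

\begin{lem}\label{smooth}
Each node of a Wahl pair can be smoothed by a $\bQ$-Gorenstein deformation of the pair which is locally trivial at the other nodes. If an exceptional sequence has an $L$-ample realization, then so does every nonempty subsequence.
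\end{lem}

\begin{proof}
The group $H^2(T_X(-\log D))$ is dual to the space of sections of the reflexive sheaf $\Omega_X(\log D)(-D)$. Such a section extends to a holomorphic $1$-form on a resolution, so it is zero. Hence local deformations of the pair extend globally. At $P_i$, with $n=n_i$, we use
$$X_t=(xy=z^n+t)\subset\bC^3/\tfrac1n(1,-1,a),\qquad D_t=(z=0).$$
If $k\ge2$, the general fiber is a Wahl pair in which $D_{i-1}$ and $D_i$ have merged. Specialization $\Cl X_t\to\Cl X$ is an isometry over $\bQ$ and preserves $j_l$ for $l\ne i$. Its image lies in $\ker j_i$, since $j_i$ is the class of the boundary of a cycle in the first homology $\bZ/n\bZ$ of the Milnor fiber. So (\ref{real}) holds for the sequence with $x_i$ omitted. Finally, ampleness is open.
\end{proof}

The next proposition treats two situations at once.

\emph{Situation F}. We are given a realization $(X,D)$ of $x_1,\dots,x_k$ with $k\ge2$ and $D_1^2<0$. Let $X\to\bar X$ contract $D_1$ to a point $\bar P$. Put $\Sigma=\bZ x_1+\bZ x_2$, and call $x_3,\dots,x_k$ the \emph{tail}.

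\emph{Situation B}. We are given the contraction $\pi\colon Y\to\bar Y$ of a $(-1)$-curve $E$, and a realization $(\bar X,\bar D)$ of an exceptional sequence $g_1,\dots,g_l$ on $\bar Y$. Let $\bar P$ be its first node. Put $o=[\cO_E(-1)]$ and $\Sigma=\bZ o+\bZ g_1\subset K_0(Y)$, and call $g_2,\dots,g_l$ the \emph{tail}. Note that $(o,g_1)$ is an exceptional pair with $\chi(o,g_1)=-\rk g_1$.

In both situations the slopes of the classes in $\Sigma$ lie on an affine line $\ell\subset\Lambda_\bQ$ whose direction has negative square. We have an isometry $\bar\varphi$ from $\Cl(\bar X)_\bQ$ onto the orthogonal complement of this direction.

\begin{prop}\label{toric}
Let $(y_1,y_2)$ be an exceptional pair in $\Sigma$ with positive ranks. The sequence formed by $y_1,y_2$ and the tail has a realization $(X',D',\varphi')$ with a birational morphism $X'\to\bar X$ contracting only $D'_1$, such that $\varphi'$ extends $\bar\varphi$.

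In Situation B, the sequence $g_1,\dots,g_l$ on $Y$ is realized by the blowup of $\bar X$ at a general point of $\bar D_l$.
\end{prop}

\begin{proof}
The last statement is immediate from (\ref{real}), if we send the new exceptional curve to $E$. We prove the first.

\emph{Step 1: the surface.} Near $\bar P$ the pair $(\bar X,\bar D)$ is toric \cite[4.15]{KM98}, say with cone $\langle v_0,v_2\rangle$. A \emph{factorization} is a pair of primitive vectors $(u_1,u_2)$ such that $v_2=T_{u_2}v_1$, where $v_1=T_{u_1}v_0$. Its \emph{type} is
$$(r_1,r_2,\delta)=(v_0\wedge u_1,\ v_1\wedge u_2,\ u_1\wedge u_2).$$
We have $v_0\wedge v_1=r_1^2$, $v_1\wedge v_2=r_2^2$, and $v_0\wedge v_2=r_1^2+r_2^2-\delta r_1r_2$. If $r_1,r_2>0$, then $v_1$ lies inside the cone. Adding this ray extracts a curve $C$ through two Wahl (or smooth) points of indices $r_1,r_2$. Its intersection numbers with the two branches of the boundary are $1/r_1^2$ and $1/r_2^2$, and
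\begin{equation}\label{square}
C^2=\frac{\delta}{r_1r_2}-\frac1{r_1^2}-\frac1{r_2^2}.
\end{equation}
Define the type of an exceptional pair $(x,y)$ to be $(\rk x,\rk y,\chi(x,y))$. If the ranks are positive, (\ref{four}) shows that $(\nu(y)-\nu(x))^2$ is also given by (\ref{square}).

The given basis of $\Sigma$ has the type of a factorization. In Situation~F we take the factorization defining $X\to\bar X$. The two values of $\delta$ agree because $D_1^2=(\nu_2-\nu_1)^2$. In Situation~B we have $v_2=T_uv_0$, and $(-v_0,u)$ has type $(0,\rk g_1,-\rk g_1)$.

The invertible moves
$$(x,y)\mapsto(y,\,x-\delta y),\qquad(u_1,u_2)\mapsto(T_{u_1}^{-1}u_2,\,u_1)$$
both change the type to $(r_2,r_1-\delta r_2,-\delta)$. Changing the sign of one member also has the same effect on both sides. These moves act transitively on the exceptional pairs in $\Sigma$. Indeed, by descent on the equation $a^2+\delta ab+b^2=1$ every class with $\chi(x,x)=1$ occurs, and each member of an exceptional pair determines the other up to sign. So there is a factorization with the type of $(y_1,y_2)$.

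Let $X'\to\bar X$ be the corresponding extraction and $D'$ the reduced preimage of $\bar D$, with $D_1'=C$. Put $\nu'_i=\nu(y_i)$ and $\xi=\nu_2'-\nu_1'$. Since $C^2=\xi^2$, we can extend $\bar\varphi$ to an isometry $\varphi'$ by $\varphi'(C)=\xi$.

\emph{Step 2: two points of $\ell$.} Put
$$\alpha=\nu_1'-\frac{\xi}{r_1^2\,\xi^2},\qquad\beta=\nu_2'+\frac{\xi}{r_2^2\,\xi^2}.$$
For each point of $\ell$ there is a unique $z\in K_0(Y)_\bQ$ of rank $1$ with that slope and with $\chi(y_1,z)=0$. By (\ref{three}) applied to $y_2,y_1,z$, we have $\chi(y_2,z)=0$ if and only if $\nu(z)=\alpha$. So $\alpha$ is the only point of $\ell$ which is the slope of a class $z$ with $\chi(\Sigma,z)=0$. In the same way $\beta$ is characterized by $\chi(z,\Sigma)=0$. Thus $\alpha$ and $\beta$ depend only on $\Sigma$. In Situation~B, the equations $\chi(o,z)=0$ and $\chi(z,o)=0$ give
\begin{equation}\label{alphabeta}
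\alpha=\nu(g_1)+E,\qquad\beta=\nu(g_1).
\end{equation}

\emph{Step 3: the marking.} Let $B$ be a Weil divisor on $X'$ and $\bar B$ its pushforward. Near $C$ it is linearly equivalent to a toric divisor with coefficients $s_0,s_1,s_2$ on the three rays. Since $B=\bar B+(B\cdot C/C^2)\,C$, we obtain
\begin{equation}\label{star}
\varphi'(B)-(s_0-s_1)\nu_1'-(s_1-s_2)\nu_2'=\bar\varphi(\bar B)-s_0\alpha+s_2\beta .
\end{equation}
Here $s_0-s_1$ and $s_1-s_2$ represent $j_1(B)$ and $j_2(B)$. The remaining $j_i(B)$ depend only on $\bar B$.

In Situation~F the same formula holds on $X$, with the same right hand side, for a divisor with pushforward $\bar B$. So the congruence in (\ref{real}) passes from $X$ to $X'$. The boundary components adjacent to $C$ have coefficients $(1,0,0)$ and $(0,0,1)$, or $(1,0,1)$ if they coincide. Applying (\ref{star}) to them gives their classes as required by (\ref{real}). The classes of the other components do not change.

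In Situation~B, by (\ref{alphabeta}) the right hand side of (\ref{star}) equals
$$\bar\varphi(\bar B)-(s_0-s_2)\nu(g_1)-s_0E.$$
Here $s_0-s_2$ represents $j_1(\bar B)$, and $K_Y=K_{\bar Y}+E$. So both conditions in (\ref{real}) follow from those for $\bar X$.
\end{proof}

\begin{lem}\label{partner}
Let $(q,p)$ be an exceptional pair with $\rk q\ge0$, $\rk p>0$ and $\chi(q,p)<0$. Let $x=aq+bp$ with $a,b>0$ and $\chi(x,x)=1$. Then there is an exceptional pair $(x',x)$ in $\bZ q+\bZ p$ with $\rk x'>0$ and $K\cdot(\nu(x)-\nu(x'))<0$.
\end{lem}

\begin{proof}
Put $h=-\chi(q,p)$ and $x'=(ha-b)q+ap$. We have $b(ha-b)=a^2-1\ge0$, so $x'$ has positive rank. Direct calculation gives $\chi(x',x')=1$, $\chi(x,x')=0$ and $\chi(x',x)=h$. Now use (\ref{two}).
\end{proof}

\section{Variation of the polarization}\label{variation}

Let $H$ be an ample real class on the rational surface $Y$. An \emph{$H$-collection} is a sequence $F_1,\dots,F_k$ of $H$-stable exceptional bundles whose classes form an exceptional sequence, such that $\mu_H(F_i)<\mu_H(F_{i+1})$ for all $i\in\bZ$. This forces $K\cdot H<0$. Conversely, if $K\cdot H<0$, a single $H$-stable exceptional bundle is an $H$-collection.

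\begin{thm}\label{existence}
If $H$ is generic in the sense of \S\ref{scaling}, every $H$-collection has an $H$-ample realization.
\end{thm}

Let $L$ be nef and big, so that $L^\perp$ is negative definite. Let $x,y,z$ be classes of positive rank and equal $L$-slope. Suppose $\chi(y,y)=1$ and $\nu(y)$ lies on the segment from $\nu(x)$ to $\nu(z)$. Then (\ref{three}) gives
\begin{equation}\label{convex}
c(x,y)+c(y,z)>c(x,z),
\end{equation}
where $c(x,y)=\chi(x,y)/(\rk x\,\rk y)$.

\begin{lem}\label{between}
Let $L$ be nef and big with $K\cdot L<0$. Let $A,B$ be $L$-semistable bundles of equal $L$-slope with $\chi(A,B)=0$. Suppose that both are stable for an ample class $N$, and that $\mu_N(A)>\mu_N(B)$. Then no $L$-stable exceptional bundle $S$ has $\nu(S)$ in the open segment between $\nu(A)$ and $\nu(B)$.
\end{lem}

\begin{proof}
By (\ref{convex}), one of $\chi(A,S)$ and $\chi(S,B)$ would be positive. The groups $\Ext^2$ vanish because $K\cdot L<0$. So there is a nonzero map $A\to S$ or $S\to B$. As $S$ is $L$-stable, the first is generically surjective and the second is injective. Both contradict $\mu_N(A)>\mu_N(S)>\mu_N(B)$.
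\end{proof}

\begin{proof}[Proof of Theorem~\ref{existence}]
We use induction on the Picard number of $Y$, and then on $\sum n_i^2$. Let $s$ be the supremum of the numbers $t$ such that $H+tK$ is ample and $F_1,\dots,F_k$ is an $(H+tK)$-collection. These conditions are open and convex, and $0<s<\infty$. Put
$$L=H+sK,\qquad L_\pm=L\pm\epsilon K .$$
Here $\epsilon>0$ is small, and is chosen so that $L_\pm$ are irrational (\S\ref{stability}). This is possible because $H$ is generic. The bundles $F_i$ are $L_-$-stable and $L$-semistable. We have $K\cdot L<0$ unless $L=0$. This is clear if $K^2\le0$, and follows from the Hodge index theorem if $K^2>0$.

It is enough to prove the following.
\begin{quote}
$(*)$ The given collection is a subsequence of an exceptional sequence which has an $L$-good realization, in which every $D_i$ with $L\cdot D_i=0$ has $K\cdot D_i<0$.
\end{quote}
Indeed, such a realization is $L_-$-ample by Lemma~\ref{ample}. By Lemma~\ref{smooth} the given collection has an $L_-$-ample realization, and this is $H$-ample by Lemma~\ref{ample} again.

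By \S\ref{scaling} there are four cases. In the first two $L$ is big. We then call a maximal run of consecutive $F_i$ of equal $L$-slope a \emph{block}, and we shift the indices so that $F_1,\dots,F_k$ is a union of blocks. The slopes $\nu_i$ in a block lie in order on a line, by genericity. So by (\ref{convex}) a block has at most two members.

\medskip
\emph{Case 1: $L$ is ample.} Call a block \emph{trivial} if it is a single $L$-stable bundle. By the choice of $s$ there is a nontrivial block. A subsheaf of $F_i$ of smaller rank cannot have slope $\nu_i$, by (\ref{congruence}). So there is a nonzero $\xi\in\Lambda$ with $L\cdot\xi=0$. It is unique up to scale, and we may assume $K\cdot\xi>0$. For sheaves of equal $L$-slope, write $A<B$ if $\nu(B)-\nu(A)$ is a positive multiple of $\xi$. This is the order of their $L_+$-slopes, and the reverse of the order of their $L_-$-slopes.

Let $F$ be a member of the collection which is not $L$-stable. Then $F$ is $L_+$-unstable. By Lemma~\ref{rigid} its Harder--Narasimhan factors for $L_+$ are rigid, hence are direct sums of copies of $L_+$-stable exceptional bundles $E_1>\dots>E_l$. By Lemma~\ref{rigid}(1), the Euler form of each factor with the quotient formed by the later factors is zero. Since $\chi(E_i,E_j)\le0$ for $i<j$ by (\ref{sign}), all these numbers vanish. Now (\ref{convex}) gives $l=2$. So there is an exact sequence
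\begin{equation}\label{kronecker}
0\to P^{\oplus b}\to F\to Q^{\oplus a}\to0,\qquad Q<F<P,
\end{equation}
with $a,b>0$ and $\chi(P,Q)=0$. By (\ref{two}), $\chi(Q,P)<0$.

The bundles $P$ and $Q$ are $L$-stable. Suppose, say, that $P$ is not. The same argument with $L_+$ and $L_-$ exchanged gives $[P]=b'[P']+a'[Q']$, where $a',b'>0$, $\chi(P',Q')=0$ and $P'<Q'$. Then $\chi(Q',P')>0$, so $\chi(P,P)>1$, which is false.

Every nontrivial block contains such an $F$. For if a block is $F_i,F_{i+1}$, then $F_{i+1}<F_i$, so $\chi(F_i,F_{i+1})>0$ by (\ref{two}). Hence there is a nonzero map $F_i\to F_{i+1}$, and the two bundles are not both $L$-stable.

We claim that the other member $F'$ of the block, if there is one, has its class in the span of $[Q]$ and $[P]$. By Lemma~\ref{between}, no $L$-stable exceptional bundle lies strictly between $Q$ and $P$, or strictly between $F$ and $F'$. So $\nu(F')$ lies on the closed segment from $\nu(Q)$ to $\nu(P)$. If $F'$ is $L$-stable, it therefore has the slope of $P$ or of $Q$, and is isomorphic to that bundle. If not, it has its own sequence (\ref{kronecker}), with $Q'<F'<P'$. The open intervals $(Q,P)$ and $(Q',P')$ meet, and neither contains an endpoint of the other. So they coincide, and the claim follows.

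Replace each nontrivial block by its pair $Q,P$. For two different blocks, the Euler forms of the new members of the later block with the new members of the earlier one are nonpositive by (\ref{sign}). A combination of them with positive coefficients equals some $\chi(F_j,F_i)=0$, so they all vanish. Thus the new sequence is an $L_+$-collection. There was only one nontrivial block, for otherwise (\ref{four}) would give $\xi^2=0$. We may assume it is the first.

By (\ref{kronecker}) the sum of the squares of the ranks has decreased. By induction the new sequence has an $L_+$-ample realization $(X,D)$. It is $L$-good, because $L=L_++\epsilon D$ and $L\cdot D_i\ge0$ for all $i$. The only component with $L\cdot D_i=0$ is $D_1$, of class $\nu(P)-\nu(Q)$. So we are in Situation~F, and $L$ is pulled back from $\bar X$.

If the nontrivial block has two members, let $(y_1,y_2)$ be their classes. If it has one, complete it to a pair $(y_1,y_2)$ by Lemma~\ref{partner}. In both cases $K\cdot(\nu(y_2)-\nu(y_1))<0$. Proposition~\ref{toric} now gives $(*)$.

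\medskip
\emph{Case 2: $L=\pi^*\bar L$, where $\pi\colon Y\to\bar Y$ contracts a $(-1)$-curve $E$ and $\bar L$ is ample.} By genericity $\bar L$ is irrational.

Let $F$ be a member of the collection. We have $\Ext^2(F,F(-E))=0$, because $L\cdot(K+E)<0$. So $F|_E$ is rigid. Hence there is an integer $m$ such that $F_0=F(-mE)$ restricts on $E$ to $\cO_E(-1)^{\oplus a}$ plus a nonzero trivial bundle. The kernel of $F_0\to\cO_E(-1)^{\oplus a}$ is trivial on $E$, so there is an exact sequence
$$0\to\pi^*G\to F_0\to\cO_E(-1)^{\oplus a}\to0,$$
where $G$ is an $\bar L$-semistable bundle on $\bar Y$. The group $\Ext^1(G,G)=\Ext^1(\pi^*G,F_0)$ injects into
$$\Ext^2(\cO_E(-1)^{\oplus a},F_0)=\Hom(F_0,\cO_E(-2)^{\oplus a})^*=0 .$$
By Lemma~\ref{rigid}, $G=S^{\oplus b}$ for an $\bar L$-stable exceptional bundle $S$. Writing $g=[\pi^*S]$ and $\theta=a/\rk F\in[0,1)$, we have $[F_0]=ao+bg$ and
$$[F]=b\bigl((1-\theta)\,g(mE)+\theta\,g((m+1)E)\bigr).$$
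Call $m$, and also $m+1$ if $\theta>0$, the \emph{levels} of $F$. The levels of $F_{i+k}$ are those of $F_i$ minus one. Let $S_i$ be the bundle $S$ obtained from $F_i$. Two members are in the same block exactly when they have the same $S$.

For classes $g,g'$ pulled back from $\bar Y$, formula (\ref{RR}) gives
$$c\bigl(g'(m'E),g(mE)\bigr)=c(g',g)-\tfrac12(m-m')(m-m'-1).$$
Let $1\le i<j\le k$ lie in different blocks. Then $\chi(S_j,S_i)\le0$ by (\ref{sign}), while $\chi(F_j,F_i)=0$. It follows that $\chi(S_j,S_i)=0$, and that
\begin{equation}\label{levels}
m-m'\in\{0,1\}\quad\text{for all levels $m$ of $F_i$ and $m'$ of $F_j$.}
\end{equation}
In particular the distinct bundles $S_i$ form an $\bar L$-collection. Let $g_1,\dots,g_l$ be their classes. By induction it has an $\bar L$-ample realization $(\bar X,\bar D)$, and we are in Situation~B.

Suppose first that each block has only one level. Then each block is a single bundle $\pi^*S_i(m_iE)$. By (\ref{levels}), after a twist and a shift of the indices we have $m_1=\dots=m_k=0$. The last statement of Proposition~\ref{toric} gives $(*)$.

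Otherwise some block, which we take to be the first, has more than one level. Apply Lemma~\ref{between} to the $L$-stable bundles $\pi^*S_1(mE)$, $m\in\bZ$. It shows that, after a twist, the slopes of this block lie on the segment from $\nu(g_1)$ to $\nu(g_1)+E$. So its levels are $0$ and $1$, and its classes lie in $\bZ o+\bZ g_1$. By (\ref{levels}) the other blocks have level $0$, so their classes are $g_2,\dots,g_l$.

If the first block has two members, let $(y_1,y_2)$ be their classes. If it has one, its class is $ao+bg_1$ with $a,b>0$, and we complete it to a pair by Lemma~\ref{partner}. Again $K\cdot(\nu(y_2)-\nu(y_1))<0$, and Proposition~\ref{toric} gives $(*)$.

\medskip
\emph{Case 3: $Y$ is a Hirzebruch surface and $L$ is a positive multiple of the fiber $f$.} Each $F_i$ is semistable on the generic fiber, so $n_i$ divides $c_1(F_i)\cdot f$. Hence $n_i$ divides $c_1(F_i)^2$, and $n_i=1$ by (\ref{congruence}).

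The classes $d_i=\nu_{i+1}-\nu_i$ satisfy $d_i\cdot f\ge0$ and $\sum_{i=1}^k d_i\cdot f=2$. A nonempty sum $d$ of fewer than $k$ consecutive $d_i$ has $d^2+K\cdot d=-2$. So $d=f$ whenever $d\cdot f=0$. Thus one or two of the $d_i$ have positive degree on $f$, the others equal $f$, and no two of the latter are adjacent. It follows that, up to twist and shift, the collection is a subsequence of the exceptional sequence
$$\cO,\quad\cO(\sigma),\quad\cO(\sigma+f),\quad\cO(-K-f)$$
for some class $\sigma$ with $\sigma\cdot f=1$. This sequence is realized by $\bF_{|\sigma^2|}$ with its toric boundary, which gives $(*)$.

\medskip
\emph{Case 4: $Y=\bP^2$.} By (\ref{sign}) the collection is exceptional in the usual sense. So it extends to an exceptional triple of bundles. The ranks of such a triple satisfy the Markov equation, and $\nu_{i+1}-\nu_i$ has degree $n_{i+2}/(n_in_{i+1})$ \cite{GR87}, \cite{R89}. The surface $\bP(n_1^2,n_2^2,n_3^2)$ with its toric boundary is a Wahl pair \cite[\S6]{H13}. Send $\cO(1)$ to the class of degree $1/(n_1n_2n_3)$. Then the first condition in (\ref{real}) holds. It implies the second, because the $D_i$ generate the class group. This realization is $H$-ample, and Lemma~\ref{smooth} completes the proof.
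\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $(X,\varphi)$ be a Wahl degeneration of $(Y,H)$. By Proposition~\ref{irred} with $m=1$ and $I=\emptyset$, the marked polarized surfaces $Y_X$ and $Y$ belong to one irreducible stack. By Theorem~\ref{hacking} and Lemma~\ref{invariance} there is a unique $H$-stable exceptional bundle $F$ on $Y$ with the rank and first Chern class of Hacking's bundle. Up to twists and duals, $F$ determines and is determined by $\pm\nu(F)=\pm\nu(X,\varphi)\in\Lambda_\bQ/\Lambda$. So the map in (1) is well defined. Corollary~\ref{injective} shows that it is injective and proves (2).

Now let $F$ be an $H$-stable exceptional bundle of rank greater than $1$. Let $U$ be the open convex cone of real classes $N$ such that $N$ is ample on $Y$, $K\cdot N<0$, and $F$ is $N$-stable. Choose a generic $N\in U$. Theorem~\ref{existence} gives an $N$-ample realization $(X,D,\varphi)$ of the single class $[F]$. By Lemma~\ref{smooth} the surface $X$ has a $\bQ$-Gorenstein smoothing, whose general fiber is rational. By (\ref{real}), $\varphi$ maps the unimodular lattice $\ker j=H_2(Y_X,\bZ)$ into $\Lambda$, hence onto $\Lambda$, and $\nu(X,\varphi)=\pm\nu(F)$.

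The minimal resolution $\tilde X$ and the reduced preimage $\tilde D$ of $D$ form a smooth anticanonical pair. A very general small deformation of such a pair has no $(-2)$-curve disjoint from $\tilde D$ \cite[\S4]{GHK15}, so we may assume this of $\tilde X$.

We claim that every class in $U$ is then ample on $X$. If not, some $L\in U$ is nef but not ample on $X$. Since $L^2>0$ and $L\cdot D>0$, there is an irreducible curve $\Gamma\ne D$ with $L\cdot\Gamma=0$. Its strict transform $\tilde\Gamma$ has negative square and $K\cdot\tilde\Gamma=-\tilde D\cdot\tilde\Gamma\le0$. So it is a $(-1)$-curve. Choose a generic $N'\in U$ near $L$ with
$$N'\cdot\Gamma<0,\qquad N'\cdot(K-\Gamma)<0,$$
and let $X'$ be an $N'$-ample realization of $[F]$. Lemma~\ref{lattice} carries $\tilde\Gamma$ to a class $e$ on $\tilde X'$ with $\chi(e)=1$. Then $e$ or $K-e$ is effective. But both have negative degree on the nef class $N'$. This proves the claim.

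In particular $H$ is ample on $X$, so the map in (1) is surjective. The claim also gives one implication in (3). For the other, let $H'$ be ample on both $X$ and $Y$, with $K\cdot H'<0$. Suppose $F$ is not $H'$-stable. Then $F$ is strictly semistable for some rational class $H''$ on the segment from $H$ to $H'$. As $H''$ is ample on $X$, part (1) gives an $H''$-stable exceptional bundle on $Y$ with the Chern character of $F$. By Lemma~\ref{invariance} it is isomorphic to $F$, a contradiction.
\end{proof}

\section{Example: Del Pezzo surfaces}\label{delpezzo}

On a del Pezzo surface every exceptional bundle is stable with respect to $-K$ \cite{G89}, \cite{KO95}. We apply Theorem~\ref{main} with $H=-K_Y$ and forget the marking.

\begin{cor}
Let $Y$ be a del Pezzo surface and $W$ the group of isometries of $\Pic Y$ which fix $K_Y$. Hacking's construction gives a bijection between
\begin{enumerate}
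\item equisingular deformation classes of surfaces $X$ with $-K_X$ ample and exactly one singular point, of Wahl type, which have a $\bQ$-Gorenstein smoothing to a deformation of $Y$, and
\item exceptional bundles of rank greater than $1$ on $Y$, modulo duals, twists, and the action of $W$ on their slopes.
\end{enumerate}
Each of these deformation classes is irreducible.
\end{cor}

\begin{ex}
Let $Y=\bP^1\times\bP^1$, $P=\cO(1,-1)$ and $Q=\cO(0,1)$. The universal extension
$$0\to P\to F\to Q^{\oplus2}\to0$$
is an exceptional bundle of rank $3$. Start from $H=(1,h)$ with $1<h<2$. The first wall is the ray through $(1,2)$, where $F$ is replaced by the pair $Q,P$. The class $\nu(P)-\nu(Q)=(1,-2)$ has square $-4$. The pair is realized on $\bF_4$ with $D_1$ the negative section, so $\bar X=\bP(1,1,4)$.

Lemma~\ref{partner} gives the class $3[Q]+2[P]$ of rank $5$. Proposition~\ref{toric} extracts from the vertex of $\bar X$ a curve of square $-4/225$ through Wahl singularities of indices $5$ and $3$. Smoothing the first of these gives the surface corresponding to $F$, with one singularity $\frac19(1,2)$.
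\end{ex}

\section{Background}\label{background}

\subsection{The Euler form}
Let $Y$ be a smooth projective rational surface. For a class $x$ of nonzero rank put $\Delta(x)=\nu(x)^2/2-\mathrm{ch}_2(x)/\rk x$. With $\eta=\nu(y)-\nu(x)$, the Riemann--Roch formula reads
\begin{equation}\label{RR}
c(x,y):=\frac{\chi(x,y)}{\rk x\,\rk y}=1+\tfrac12\eta\cdot(\eta-K)-\Delta(x)-\Delta(y).
\end{equation}
Writing $\nu_x$ for $\nu(x)$, we deduce
\begin{gather}
c(x,y)-c(y,x)=-K\cdot(\nu_y-\nu_x),\label{two}\\
c(x,y)+c(x',y')-c(x,y')-c(x',y)=-(\nu_x-\nu_{x'})\cdot(\nu_y-\nu_{y'}),\label{four}\\
c(x,y)+c(y,z)-c(x,z)=c(y,y)-(\nu_y-\nu_x)\cdot(\nu_z-\nu_y).\label{three}
\end{gather}
If $x\in K_0(Y)$ has rank $n>0$ and $\chi(x,x)=1$, then $1=n^2+(n-1)c_1^2-2nc_2$. So $c_2$ is determined by $n$ and $c_1$, and
\begin{equation}\label{congruence}
c_1(x)^2\equiv-1\bmod n .
\end{equation}
In particular $\nu(x)$ has order exactly $n$ in $\Lambda_\bQ/\Lambda$.

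\subsection{Stability}\label{stability}
Slope stability of a torsion-free sheaf makes sense for any nef real class $L$. If $A,B$ are $L$-semistable and $\mu_L(A)-\mu_L(B)<-K\cdot L$, then $\Ext^2(A,B)=0$ by Serre duality. If moreover $\mu_L(A)>\mu_L(B)$, then $\Hom(A,B)=0$, and so
\begin{equation}\label{sign}
\chi(A,B)=-\dim\Ext^1(A,B)\le0.
\end{equation}

For a fixed sheaf, the saturated subsheaves which destabilize it somewhere in a compact subset of the ample cone have finitely many first Chern classes. This follows from Grothendieck's lemma \cite[1.7.9]{HL97}, applied at the vertices of a rational polytope containing the subset. So stability is an open convex condition on an ample class $L$. Moreover, if a sheaf is $L$-semistable, its Harder--Narasimhan factors for a class near $L$ are $L$-semistable with the same $L$-slope.

We call $L$ \emph{irrational} if $L\cdot\xi\ne0$ for all nonzero $\xi\in\Lambda$. The next lemma goes back to Mukai; compare \cite{KO95}.

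\begin{lem}\label{rigid}
Let $L$ be ample with $K\cdot L<0$, and let $G$ be an $L$-semistable sheaf which is rigid, that is, $\Ext^1(G,G)=0$.
\begin{enumerate}
\item Let $0\to A\to G\to B\to0$ be exact, with $A,B$ semistable of equal $L$-slope and $\Hom(A,B)=0$. Then $A$ and $B$ are rigid and $\chi(A,B)=0$.
\item If $L$ is irrational, then $G\simeq S^{\oplus b}$ for an $L$-stable exceptional bundle $S$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) All groups $\Ext^2$ among $A,B,G$ vanish. So $\Ext^1(A,G)$, $\Ext^1(G,B)$ and $\Ext^1(A,B)$ are quotients of $\Ext^1(G,G)=0$. Then $\Ext^1(A,A)$ and $\Ext^1(B,B)$ are quotients of $\Hom(A,B)=0$.

(2) A stable sheaf $S$ has $\chi(S,S)\le1$. If equality holds then $S$ is exceptional. It is also locally free, since otherwise its reflexive hull would violate the inequality.

Now $\chi(G,G)>0$, so $\Delta(G)<\frac12$. The stable factors of $G$ all have slope $\nu(G)$, so one of them, $S$, has $\Delta(S)<\frac12$. Thus $S$ is an exceptional bundle. The evaluation map $\Hom(S,G)\otimes S\to G$ is injective, and its cokernel $B$ is torsion-free and semistable, with $\Hom(S,B)=0$. By (1), $B$ is rigid. If $B\ne0$, then $\nu(B)=\nu(S)$ and $\Delta(B)<\frac12$. So $\chi(S,B)>0$, which contradicts $\Hom(S,B)=\Ext^2(S,B)=0$.
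\end{proof}

\begin{lem}\label{invariance}
Let $H$ be ample with $K\cdot H<0$ and let $F$ be an $H$-stable exceptional bundle. Every $H$-semistable sheaf with the Chern character of $F$ is isomorphic to $F$. In a connected family of marked surfaces polarized by a divisor $H$, if one member carries such a bundle then all members do.
\end{lem}

\begin{proof}
If $G$ is such a sheaf, then $\chi(F,G)=1$ and $\Ext^2(F,G)=0$. A nonzero map $F\to G$ is injective, hence an isomorphism.

The members carrying the bundle form an open set, because $F$ is unobstructed. By Langton's theorem \cite[2.B.1]{HL97}, a member in the closure of this set carries a semistable sheaf with the same Chern character. Its stable factors have $\Ext^2=0$, so they deform to the nearby members. By the first statement, the direct sum of the deformed factors is the stable exceptional bundle there. So there is only one factor, and it is an exceptional bundle as in the proof of Lemma~\ref{rigid}.
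\end{proof}

\subsection{Scaling}\label{scaling}
We call a real class $A$ on a smooth rational surface \emph{generic} if no nonzero integral class is orthogonal to both $A$ and $K$. Generic classes are dense. If $A$ is generic then so is each $A+sK$, and the integral classes orthogonal to $A+sK$ form a group of rank at most one.

Let $A$ be generic and ample, and let $s>0$ be the largest number such that $L=A+sK$ is nef. The face of the cone of curves on which $L$ vanishes is $K$-negative. By the cone theorem \cite[3.7]{KM98} and genericity it is a single extremal ray, and there are three possibilities \cite[1.28]{KM98}. The ray is spanned by a $(-1)$-curve, and $L$ is the pullback of a generic ample class on the contracted surface. Or it is spanned by a fiber of a Hirzebruch surface, and $L$ is a positive multiple of that fiber. Or the surface is $\bP^2$, the ray is spanned by a line, and $L=0$.

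\end{document}
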